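\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\lev}{\mathfrak l}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\PP}{\mathfrak P}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tT}{\widetilde{\mathbb T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ch}{Ch}
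\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}

\title{On the Second Cohomology of Bianchi Groups at Infinite Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every class in the second cohomology of a congruence subgroup of a Bianchi group, with finite constant coefficients, dies on a smaller congruence subgroup. This is the analogue, for the tower of all congruence subgroups, of the vanishing conjecture of Calegari and Emerton. It implies that, for every imaginary quadratic field and every prime $p$, the maximal pro-$p$ quotient of the congruence kernel is a free pro-$p$ group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\OO$ be the ring of integers of an imaginary quadratic field. Bianchi modular forms and their torsion analogues live in the cohomology of the Bianchi group $\SL_2(\OO)$ and of its principal congruence subgroups $\Gamma(N)$. A classical cusp form contributes to a single degree. A Bianchi cusp form contributes to degrees one and two, and the two contributions cancel in the Euler characteristic. This is why dimensions are so hard to compute, and it is also why classes modulo $p$ may fail to lift. A basic problem is therefore to understand what becomes of degree two as the level grows.

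With complex coefficients every class survives in every cover. Using Lefschetz numbers, \c{S}eng\"un and T\"urkelli showed in \cite{ST} that the cuspidal cohomology of $\Gamma(p^n)$ has dimension $\gg p^{3n}$ when the class number is one and $p$ is inert. Calegari and Emerton gave the upper bound $p^{5n}$ in \cite{CE09}.

With finite coefficients a class can die. In 1970 Serre \cite{Serre} found that many classes of degree one survive on all congruence subgroups, so that the congruence kernel of $\SL_2(\OO)$ is infinite. Mel'nikov \cite{Mel} proved that the congruence kernel of $\SL_2(\Z)$ is a free profinite group. For Bianchi groups, Lubotzky \cite{Lub} showed that the kernel contains a free profinite group of infinite rank, but the second cohomology stands in the way of determining it. Grunewald, Jaikin-Zapirain and Zalesskii proved in \cite{GJZ} that every class of degree two dies on some subgroup of finite index. That subgroup need not be a congruence subgroup.

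Calegari and Emerton conjectured in \cite{CE11,CE12} that $\varinjlim_n H^2(\Gamma(Np^n),\F_p)=0$. For Shimura varieties the corresponding vanishing goes back to Scholze \cite{Sch}. For tori it is Leopoldt's conjecture, whose analogue for the tower of all congruence subgroups is Chevalley's theorem on units \cite{Chev}. For Bianchi groups the closest results come from the patching method of Calegari and Geraghty \cite{CG} and of Gee and Newton \cite{GN}. It removes the extra degree at auxiliary levels, for systems of Hecke eigenvalues with large residual Galois image, given local-global compatibility at $p$.

In this paper we prove the analogue of Chevalley's theorem for all Bianchi groups, with no condition on the field, the prime or the Hecke eigenvalues. The conjecture for the $p$-power tower alone remains open, and we do not improve the exponents quoted above. The results and the method are summarized in Section \ref{summary}. Section \ref{sec_hecke} introduces the Hecke algebras. Section \ref{sec_iwasawa} contains a general bound for Iwasawa modules. We bound the dimension of the Hecke algebra from below in Section \ref{sec_lower} and from above in Section \ref{sec_upper}, and we compare the two bounds in Section \ref{sec_end}.

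The main difficulty is that nothing may be assumed about residual representations. Eisenstein maximal ideals, ramified primes and the prime $2$ all have to be treated. We replace local-global compatibility at $p$ by a statement about Casimir operators, and we replace patching by the uniform Brian\c{c}on--Skoda theorem.

\subsection{Set-up}
Throughout, $K$ is any imaginary quadratic field, $\OO$ is its ring of integers and $p$ is any prime. For an integer $N\ge 1$, $\Gamma(N)$ is the kernel of $\SL_2(\OO)\to\SL_2(\OO/N)$. We write $E_{k,l}(\OO)$ for the $\SL_2(\OO)$-module ${\rm Sym}^k\OO^2\otimes\overline{{\rm Sym}^l\OO^2}$. The \emph{congruence kernel} is
$$C=\ker\big(\widehat{\SL_2(\OO)}\to\SL_2(\widehat\OO)\big).$$
For a finite set $S$ of primes of $K$, $G_S$ is the Galois group of the maximal extension of $K$ unramified outside $S$. The word \emph{determinant}, applied to a group, is used in the sense of Chenevier \cite{Che}.

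\subsection{Summary of Results}\label{summary}

Our main result is the following.

\begin{theorem}\label{thm_main}
Let $N\geq 1$ and let $A$ be a finite abelian $p$-group. There is an integer $N'=Np^nq_1\cdots q_k$, with distinct primes $q_i\equiv 1 \bmod p$, such that the restriction map
$$H^2(\Gamma(N),A)\longrightarrow H^2(\Gamma(N'),A)$$
is zero. In particular $\varinjlim_N H^2(\Gamma(N),A)=0$ for every finite abelian group $A$.
\end{theorem}

Thus every obstruction to lifting a torsion class modulo a higher power of $p$ disappears at some congruence level.

\begin{corollary}\label{cor_lift}
\begin{enumerate}
\item For every $n$, every homomorphism $\Gamma(N)\to\Z/p$ lifts to $\Z/p^n$ on a smaller principal congruence subgroup.
\item For all $k,l\ge0$, the group $\varinjlim_N H^2(\Gamma(N),E_{k,l}(\OO))$ is divisible.
\end{enumerate}
\end{corollary}

We also obtain a pro-$p$ version of Mel'nikov's theorem for Bianchi groups.

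\begin{theorem}\label{thm_kernel}
For every prime $p$ we have $H^2(C,\F_p)=0$, and the maximal pro-$p$ quotient of $C$ is a free pro-$p$ group of countably infinite rank. In particular $C^{\rm ab}\simeq\widehat\Z^{\mathbb N}$.
\end{theorem}

Here is the method. If Theorem \ref{thm_main} fails, there is a nonzero class $h$ in the second completed homology modulo $p$ which lifts to all auxiliary levels. We call such a class \emph{persistent}. Let $\T$ be the Hecke algebra. We prove two statements about the Krull dimension of $\T/\Ann(h)$.
\begin{enumerate}
\item If $h$ is persistent, the dimension is at most $5$, see Theorem \ref{thm_upper}. This uses Taylor--Wiles primes chosen at a point with values in a local field of characteristic $p$, an idea of Skinner and Wiles \cite{SW}.
\item If the dimension is at most $5$, then $h$ is killed by a bounded power of certain explicit Hecke operators $D_\ell$, see Theorem \ref{thm_lower}. This uses the boundary of a Shimura variety for ${\rm U}(2,2)$.
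\end{enumerate}
The second conclusion is impossible at a level with enough diamond operators.

Several ideas in (2) come from recent work. Infinitesimal characters in families are due to Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS}. Ivan\v{c}i\'c and McDonald \cite{IM} carried them from ${\rm U}(n,n)$ to $\GL_n$ by Poincar\'e duality, with $p$ inverted and at generic non-Eisenstein ideals. Sorgdrager \cite{Sor} bounded the dimension of Banach representations of $\GL_2$ with an infinitesimal character for $p>2$, and Section \ref{sec_iwasawa} is a variant of that bound. Section \ref{subsec_outside} adapts an argument of Koshikawa \cite{Kos} and of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}.

%------------------------------------------------------------------

\section{Completed homology and Hecke algebras}\label{sec_hecke}

It is convenient to work with $\GL_2$. A \emph{tame level} is an open subgroup $U=\prod_{v\nmid p}U_v$ of $\prod_{v\nmid p}\GL_2(\OO_v)$. With it we fix a finite set $S$ of primes of $K$, stable under complex conjugation. We require $S$ to contain the primes above $2p$, the ramified primes and the primes where $U_v\neq\GL_2(\OO_v)$. For an open subgroup $U_p$ of $1+p^2M_2(\OO\otimes\Z_p)$, put
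$$Y(UU_p)=\GL_2(K)\backslash\big(\mathbb H^3\times\GL_2(\mathbb A_{K,f})/UU_p\big).$$
This is a finite union of noncompact hyperbolic $3$-manifolds. Let
$$H(U)=\varprojlim_{U_p}H_2(Y(UU_p),\F_p).$$

\begin{lemma}\label{lem_top}
\begin{enumerate}
\item If $L_0$ is a uniform open subgroup of $1+p^2M_2(\OO\otimes\Z_p)$, then $H(U)$ is a submodule of a free $\F_p[[L_0]]$-module of finite rank.
\item Let $U'$ be a normal subgroup of $U$ with finite quotient $\Delta$, and let $\nu=\sum_{\delta\in\Delta}\delta$. If $h\in H(U')$ and $\nu h=0$, then $h$ maps to zero in $H(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $Y(UL_0)$ is homotopy equivalent to a finite $2$-complex. So $H(U)$ is the module of cycles in the free $\F_p[[L_0]]$-module of completed $2$-chains, which gives (1). The $2$-chains at level $U'$ form a free $\F_p[\Delta]$-module whose coinvariants are the $2$-chains at level $U$. In a free module, the kernel of $\nu$ is the kernel of the map to the coinvariants. This gives (2).
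\end{proof}

\subsection{Auxiliary levels}
An \emph{auxiliary datum} $(Q,n)$ consists of an integer $n\ge1$ and a finite set $Q$ of split primes $\q\notin S$ of norm $\equiv1\bmod p^n$. Let $U_{Q,0}\subset U$ be given by the Iwahori subgroups at $Q$. The diagonal entries define a surjection from $U_{Q,0}$ to
$$\Delta=\prod_{\q\in Q}\big((\OO/\q)^\times\otimes\Z/p^n\big)^2\simeq(\Z/p^n)^{2|Q|}.$$
Let $U_Q$ be its kernel. We write $\langle u,u'\rangle_\q$ for the elements of the factor at $\q$. A class $h\in H(U)$ is \emph{persistent} if it lies in the image of $H(U_Q)$ for every auxiliary datum.

Hecke operators act on homology by the transpose of their action on cohomology. Let $\T_Q$ be the closed ring of endomorphisms of $H(U_Q)$ generated by $\Delta$ and by the usual operators $T_v,S_v^{\pm1}$ for $v\notin S\cup Q$. By Lemma \ref{lem_top}(1) it is a finite product of profinite local rings. We write $\T$ when $Q$ is empty.

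\begin{theorem}[Scholze, Hevesi]\label{thm_galois}
There is an absolute constant $e_0$ with the following property. There are a closed ideal $J\subset\T_Q$ with $J^{e_0}=0$ and a continuous two-dimensional determinant of $G_{S\cup Q}$ with values in $\T_Q/J$, whose characteristic polynomials satisfy
\begin{align*}
P_{\Frob_v}(X)&=X^2-T_vX+{\bf N}(v)S_v &&\text{for } v\notin S\cup Q,\\
P_\tau(X)&=(X-\langle u,1\rangle_\q)(X-\langle 1,u\rangle_\q) &&\text{for } \q\in Q.
\end{align*}
Here $\tau$ is an element of inertia at $\q$ and $u$ is the unit attached to it by local class field theory. The ring $\T_Q/J$ is Noetherian.
\end{theorem}

\begin{proof}
At each finite level, \cite[Theorem 1.6]{Hev}, which refines \cite{Sch}, gives the determinant modulo an ideal of bounded nilpotence degree, at every maximal ideal. It also says that at $v\notin S$ the coefficients of the characteristic polynomials are the elements of the integral Bernstein centre which interpolate the local Langlands correspondence. The Hecke algebra of $U_{Q,\q}$ over $\Z_p$ is torsion-free, so we may compute these elements on irreducible representations in characteristic zero. Those with $U_{Q,\q}$-invariants are subquotients of tame principal series $\Ind(\chi_1\otimes\chi_2)$. The diagonal units act on the invariants through $\chi_1\otimes\chi_2$ and $\chi_2\otimes\chi_1$. This gives the formula for $P_\tau$.

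By Chebotarev's theorem the determinant is unique and takes values in the ring generated by the $T_v$ and $S_v^{\pm1}$. For the same reason, at each finite level there is a smallest ideal modulo which it exists with the stated properties. These ideals are compatible, and $J$ is their limit. The last assertion follows from \cite[Proposition 3.7]{Che}.
\end{proof}

%------------------------------------------------------------------

\section{A dimension bound for Iwasawa modules}\label{sec_iwasawa}

Let $\mathbf G$ be the quasi-split unitary group in four variables attached to $K/\Q$. Let $\mathbf P=\mathbf L\mathbf N$ be its Siegel parabolic subgroup, so that $\mathbf L={\rm Res}_{K/\Q}\GL_2$. The Lie algebra of $\mathbf G(\Q_p)$ is $\g=\bar\n\oplus\lev\oplus\n$, with summands of dimension $4$, $8$ and $4$.

\subsection{Filtrations}
Take a basis $Y_1,\dots,Y_{16}$ of $\g$ adapted to this decomposition, and integer weights $w_i\ge2$. Multiply the basis by a large power of $p$. Then $G_0=\exp(\sum\Z_pY_i)$ is a uniform group, and
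$$\exp\Big(\sum t_iY_i\Big)\longmapsto\min_i\,(v_p(t_i)+w_i)$$
is a $p$-valuation whose graded Lie algebra is abelian. Write $G_0\cap\mathbf P(\Q_p)=L_0N_0$, and put $\Lambda=\Z_p[[G_0]]$, $\Omega=\F_p[[G_0]]$ and $X_i=\exp(Y_i)-1$.

Let $W$ be the ring of Witt vectors of a finite field $\F$, and let $B=W[[G_0]][[x_1,\dots,x_d]]$ with central variables $x_i$. For $0<\epsilon,\epsilon'\le1$ define
$$v\Big(\sum c_{\alpha\beta}X^\alpha x^\beta\Big)=\min_{\alpha,\beta}\big(v_p(c_{\alpha\beta})+\epsilon\, w\cdot\alpha+\epsilon'|\beta|\big).$$
For $\epsilon=1$ we have $v(X^\alpha X^{\alpha'}-X^{\alpha+\alpha'})>v(X^{\alpha+\alpha'})$ by \cite[III.2.3.3]{Laz}. Since the coefficients are integral, the same holds for smaller $\epsilon$. So $v$ is a valuation, and its graded ring is the commutative polynomial ring $\F[\pi,X,x]$, where $\pi$ is the symbol of $p$. We write $\gr(f)$ for the symbol of $f$. The completion $B_v$ of $B[1/p]$ contains the locally analytic distribution algebra $D(G_0)$ of \cite{ScT}, in which $Y_i=\log(1+X_i)$.

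The weights $w_i$ also filter $\Omega$, with graded ring $\F_p[X]$. For a finitely generated $\Omega$-module $M$, let $\Ch(M)\subset\mathbb A^{16}$ be the support of $\gr M$ for a good filtration. We use three standard facts. First, $\Ch$ takes extensions to unions. Second, $\dim M:=\dim\Ch(M)$ is the degree of growth of the length of $M/\m_\Omega^jM$. Third, $\Ch(\Ext^i_\Omega(M,\Omega))\subset-\Ch(M)$, where the sign comes from turning right modules into left modules.

Let $Z_\n\subset\mathbb A^{16}$ be defined by $X_i=0$ for all $Y_i\in\n$.

\subsection{Symbols of Casimir operators}

\begin{lemma}\label{lem_symbols}
The basis and the weights can be chosen so that there are finitely many polynomials $f\in\F_p[X]$ with the following properties.
\begin{enumerate}
\item Their common zero set $Z$ satisfies $Z=-Z$ and $\dim(Z\cap Z_\n)=6$.
\item For each $f$ there are an element $u=\sum_j r_jz_j$ of the enveloping algebra of $\g$, with all $z_j$ central, and a sequence of $\epsilon$ tending to zero along which $v(r_j)-v(u)\to+\infty$ and $\gr(u)$ is a power of $f$ times a unit of $\F_p[\pi^{\pm1}]$.
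\end{enumerate}
\end{lemma}

\begin{proof}
Use the trace form to identify $\g^*$ with $\g$, and $\lev^*$ with $M_2(K\otimes\Q_p)$. Write the general element of $\lev^*$ as $\left(\begin{smallmatrix}a&b\\c&t-a\end{smallmatrix}\right)$. Expand $a,b,c,t$ in a $\Z_p$-basis of $\OO\otimes\Z_p$. If $p$ ramifies, take this basis to be $1,\varpi$ with $\varpi$ a uniformizer. The eight coordinates $a_1,a_2,\dots,t_1,t_2$ form a basis of $\lev$. Complete it by any bases of $\n$ and $\bar\n$.

Let $q$ be one of the four coordinates of $t$ and $a^2+bc$. A linear form on $\g$ which kills $\n$ corresponds to an element of $\lev\oplus\n$, and $q$ vanishes on it if it is nilpotent. The Nullstellensatz therefore gives a homogeneous identity
$$\sum_j r_jz_j=q^k+q'$$
in ${\rm Sym}\,\g$, where the $z_j$ are invariants of positive degree and $q'\in\n\,{\rm Sym}\,\g$. We define $u$ by symmetrizing each $r_j$ and $z_j$.

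For the moment allow real weights. Give the basis vector $y$ the weight $p^{\theta_y}$, and put $\epsilon=p^s$. For $s\ll0$ the series for the logarithm shows that
$$v(y)=s+\theta_y+\phi(s+\theta_y),\qquad \phi(s)=\min_{n\in\Z}\,(p^{n+s}-n-s).$$
The function $\phi$ has period one. Since $p^s-s$ is strictly convex, $\phi$ attains its minimum on a single class $s_0$ modulo $\Z$. When $s+\theta_y\equiv s_0$, the minimizing $n$ is unique and $\gr(y)=\pi^{-n}X_y^{p^n}$.

Set $\theta_y=0$ on $t_1$, $t_2$ and $\bar\n$, and use the following table.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
 & $a_1$ & $a_2$ & $b_1$ & $b_2$ & $c_1$ & $c_2$\\ \hline
$p$ unramified & $0$ & $0$ & $1/2$ & $1/2$ & $-1/2$ & $-1/2$\\ \hline
$p$ ramified & $0$ & $-1/2$ & $1/4$ & $-1/4$ & $-1/4$ & $-3/4$\\ \hline
\end{tabular}
\end{center}
Every term $\lambda yy'$ of $a^2+bc$ satisfies $v_p(\lambda)+\theta_y+\theta_{y'}\ge0$. Fix a value $\theta$ from the relevant row, and let $s\to-\infty$ with $s+\theta\equiv s_0$. The terms of least valuation are then exactly those for which equality holds and $\theta_y\equiv\theta_{y'}\equiv\theta$ modulo $\Z$.

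If $p$ is unramified, $\theta=0$ selects $a^2$ modulo $p$ and $\theta=1/2$ selects $bc$ modulo $p$. We take as polynomials $f$ the coordinates of these two expressions, with $a_i,b_i,c_i$ replaced by $X_{a_i},X_{b_i},X_{c_i}^p$. As $\OO\otimes\bar\F_p\simeq\bar\F_p^{\,2}$, their zero set in these six variables has dimension two. If $p$ ramifies, the four classes of $\theta$ select the single terms in $a_1^2$, $a_2^2$, $b_1c_2$ and $b_2c_1$. Each of these is the unique lowest term of one of the two coordinates of $a^2+bc$. We take $f=X_{a_1}$, $X_{a_2}$, $X_{b_1}X_{c_2}^p$, $X_{b_2}X_{c_1}$, and again the zero set has dimension two. In both cases we add $X_{t_1}$ and $X_{t_2}$, which come from $q=t_1,t_2$ and $\theta=0$. The four variables from $\bar\n$ are free, so (1) holds.

Now take $\theta_y$ on $\n$ so large that $v(q')>v(q^k)$ in all these cases. A monomial of degree $j$ in the $Y_i$ has valuation $js+O(1)$. So terms of lower degree become negligible as $s\to-\infty$, and we get $\gr(u)=\gr(q)^k$ and $v(r_j)-v(u)\to+\infty$.

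We have used finitely many strict inequalities, and they do not change under $s\mapsto s-1$. They remain true if the weights are replaced by nearby rational numbers, with equal weights kept equal. Clearing denominators and rescaling $\epsilon$, we obtain integer weights.
\end{proof}

We fix these choices. The next result bounds a fibre modulo $p$ by means of information in characteristic zero.

\begin{proposition}\label{prop_casimir}
Let $M$ be a $B$-module which is finitely generated over $\Lambda$ and has no $p$-torsion. Suppose that every element $z$ of the centre of the enveloping algebra acts on $D(G_0)\otimes_\Lambda M$ as a power series $F_z(x)$ over $W[1/p]$ which converges on the open unit polydisc. Then $\Ch(M/(p,x)M)\subset Z$.
\end{proposition}

Note that $F_z(x)$ does act, because a power of each $x_i$ maps $M$ into $\m_\Lambda M$.

\begin{proof}
Write $M=B^r/I$, and let $I_0$ be the image of $I$ in $(\F\otimes\Omega)^r$. Order the monomials $X^\alpha x^\beta e_j$ first by $|\beta|$, then by $w\cdot\alpha$, and then lexicographically. For $g\in B^r$ not divisible by $p$, let $\mu(g)$ be the least monomial of $g$ with a unit coefficient. By Dickson's lemma there are $g_1,\dots,g_k\in I$ such that every $\mu(g)$ with $g\in I$ is divisible by one of the $\mu(g_i)=X^{\alpha_i}x^{\beta_i}e_{j_i}$. Call a monomial \emph{standard} if no $\mu(g_i)$ divides it. Since $M$ has no $p$-torsion, an element of $I$ which involves only standard monomials is zero.

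Fix $\epsilon'$ with $\epsilon'(|\beta_i|+1)<1$ for all $i$, and let $\epsilon$ satisfy $\epsilon\,w\cdot\alpha_i<\epsilon'$ for all $i$. Then $\gr(g_i)$ consists of the terms of $g_i$ with unit coefficient, $|\beta|=|\beta_i|$ and $w\cdot\alpha=w\cdot\alpha_i$. Its least monomial is $\mu(g_i)$. Given $g\in I$, divide $\gr(g)$ by the $\gr(g_i)$, with a remainder made of standard monomials. Lift, subtract and repeat. The process converges and writes $g$ as a combination of the $g_i$ plus a standard remainder. The remainder lies in $I$, so it is zero. Hence the $\gr(g_i)$ generate $\gr I$. After setting $x=0$, each $\gr(g_i)$ is either zero or the symbol of the image of $g_i$ in $I_0$. Therefore
\begin{equation}\label{eq_special}
\text{the substitution $x=0$, $\pi=1$ maps $\gr I$ into $\gr I_0$.}
\end{equation}

Let $f$ and $u$ be as in Lemma \ref{lem_symbols}, and put $u'=\sum_j r_j(z_j-F_{z_j}(x))\in B_v$. The numbers $v(F_{z_j})$ do not depend on $\epsilon$. So $\gr(u')=\gr(u)$ for a small enough $\epsilon$ in the given sequence. Let $\bar I$ be the closure of $I[1/p]$ in $B_v^r$. The natural map $D(G_0)\otimes_\Lambda M\to B_v^r/\bar I$ is continuous and commutes with the $x_i$, so $u'e_j\in\bar I$ for all $j$. Thus $\gr(u)e_j\in(\gr I)[\pi^{-1}]$. By \eqref{eq_special}, a power of $f$ kills $\F[X]^r/\gr I_0=\gr(M/(p,x)M)$.
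\end{proof}

\subsection{Small modules}
Consider modules over the polynomial ring $\Omega[x_1,\dots,x_d]$ which are finitely generated over $\Omega$. Call such a module $M$ \emph{small} if $\Ch(M/xM)\subset Z$.

\begin{lemma}\label{lem_small}
\begin{enumerate}
\item Subquotients and extensions of small modules are small.
\item If $M$ is small, then so is every $\Ext^i_\Omega(M,\Omega)$.
\item If $t$ is a topologically nilpotent endomorphism of a finitely generated $\Omega$-module $M$, then $\dim M\le\dim(M/tM)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $M'\subset M$, the Artin--Rees lemma for the central ideal $(x)$ shows that $M'/xM'$ is a subquotient of some $M/(x)^kM$. The rest of (1) is clear.

For (2), let $\mathcal K$ be the Koszul complex on $x$. Let $M^\bullet$ be a complex of $\Omega[x]$-modules whose total cohomology is finitely generated over $\Omega$. We claim that all $H^i(M^\bullet)$ are small if and only if the cohomology of $\mathcal K\otimes M^\bullet$ has $\Ch\subset Z$. The Koszul homology of a small module is small and killed by $x$, which gives one direction. For the other, the top cohomology of $\mathcal K\otimes M^\bullet$ is the top cohomology of $M^\bullet$ modulo $x$, and we truncate and use induction. The second condition is preserved by $R\Hom_\Omega(-,\Omega)$, since $\mathcal K$ is self-dual and $Z=-Z$.

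For (3), choose $k$ with $t^kM\subset\m_\Omega M$. The length of $M/\m_\Omega^jM$ is then at most $kj$ times the length of $M/(tM+\m_\Omega^jM)$.
\end{proof}

%------------------------------------------------------------------

\section{Lower bounds for the Hecke algebra}\label{sec_lower}

Given a tame level $U$, choose a tame level $\widetilde U$ for $\mathbf G$ which is hyperspecial outside $S$ and satisfies $\widetilde U\cap\mathbf P=U\ltimes(\widetilde U\cap\mathbf N)$. Let $\X$ be the Borel--Serre compactification of the locally symmetric space of $\mathbf G$ at level $\widetilde UG_0$. It is an oriented $8$-manifold with boundary. We write $\tH_i$, $\tH_i^{BM}$ and $\tH_i^\partial$ for the completed homology of $\X$, $(\X,\partial\X)$ and $\partial\X$. These are finitely generated $\Lambda$-modules.

Let $\tT$ be the tensor product of the spherical Hecke algebras over $\Z_p$ of the groups $\mathbf G(\Q_\ell)\simeq\GL_4(\Q_\ell)$, where $\ell$ runs over the split primes not below $S$. In terms of the Satake parameters $\alpha_1,\dots,\alpha_4$ at $\ell$, define
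$$D_\ell=\prod_{i\neq j}(\alpha_i/\alpha_j-\ell)\in\tT.$$
It is fixed by the involution $\iota$ of $\tT$ induced by $g\mapsto g^{-1}$. For $R=\Z_p$ or $\F_p$, Poincar\'e duality gives a spectral sequence
\begin{equation}\label{eq_PD}
\Ext^a_{R[[G_0]]}\big(\tH_b(R),R[[G_0]]\big)\Longrightarrow\tH^{BM}_{8-a-b}(R),
\end{equation}
which is $\tT$-equivariant up to $\iota$, see \cite[\S1.3]{CE12}.

\subsection{The boundary}
The unnormalized Satake transform for $\mathbf P$ is a homomorphism $\tT\to\T$. Let $\ell=v\bar v$ with $\ell\equiv1\bmod p$. By \cite[\S5]{NT}, this homomorphism sends the Hecke polynomial of $\GL_4$ at $v$ to $P_{\Frob_v}P^\vee_{\Frob_{\bar v}}$, where $P^\vee$ is the monic polynomial whose roots are the inverses of those of $P$. Hence for such $\ell$,
\begin{equation}\label{eq_disc}
D_\ell\longmapsto(\text{a unit})\cdot{\rm disc}\big(P_{\Frob_v}P^\vee_{\Frob_{\bar v}}\big).
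\end{equation}
For an $\F_p[[L_0]]$-module $H$, put $\Ind H=\Omega\otimes_{\F_p[[L_0N_0]]}H$, with $N_0$ acting trivially on $H$. This functor is exact.

\begin{lemma}\label{lem_boundary}
With coefficients $\Z/p^m$ or $\Z_p$, we have $\tH_i^\partial=0$ for $i\ge3$, and hence $\tH_i=\tH_i^{BM}$ for $i\ge4$. Moreover $\Ind H(U)$ is a $\tT$-equivariant direct summand of $\tH_2^\partial(\F_p)$.
\end{lemma}

\begin{proof}
The boundary is the union of the closures of the two strata attached to the maximal parabolic subgroups, and these closures meet in the stratum of the Borel subgroup. Each stratum fibres in nilmanifolds over locally symmetric spaces of the Levi subgroup, and the higher homology of the nilmanifolds dies in the $p$-adic tower. So the completed homology of a stratum is a finite sum of modules induced from the completed homology of the Levi subgroup. The three Levi subgroups give Bianchi manifolds, open modular curves and finite sets, of homotopy dimension $2$, $1$ and $0$. By the Mayer--Vietoris sequence, $\tH_i^\partial$ agrees for $i\ge2$ with the completed homology of the Siegel stratum, which vanishes for $i\geq 3$. The trivial double coset in $\mathbf P(\mathbb A_f)\backslash\mathbf G(\mathbb A_f)/\widetilde UG_0$ contributes the summand $\Ind H(U)$. The Hecke operators act on it through the Satake transform, see \cite[\S3]{NT}.
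\end{proof}

\subsection{Outside the middle degree}\label{subsec_outside}
The following is a quantitative form of the vanishing theorem of Caraiani and Scholze \cite{CS}. It is proved in \cite[\S2]{AHTW} with an extra integer factor, which is prime to $p$ exactly when $p\nmid|\GL_4(\F_\ell)|$. We need $\ell\equiv1\bmod p$, so we go through the argument. We avoid the factor by using an excursion operator that vanishes on all the non-ordinary strata, and by descending to hyperspecial level with coinvariants.

\begin{proposition}\label{prop_vanishing}
There is an absolute constant $e_1$ such that $D_\ell^{e_1}$ kills $\tH_i(\Z/p^m)$ and $\tH_i(\Z_p)$ for all $i\neq4$, all $m$ and all split primes $\ell$ not below $S$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_boundary} and Poincar\'e duality at finite level, it suffices to kill $H^i_c$ for $i>4$ at every finite level. By \cite[\S2.1]{CS} our spaces are unions of components of Shimura varieties for the similitude group $\mathbf G'$, so we may work with those. Let $R$ be the ring of integers of $\Q_p(\sqrt\ell)$. Let $\mathcal C$ be the complex of smooth representations of $\mathbf G'(\Q_\ell)$ which computes the compactly supported cohomology with coefficients $R/p^m$ at infinite level at $\ell$.

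We use Mantovan's formula in the form of \cite[Theorem 1.13]{HL}, with coefficients as in \cite[\S2]{AHTW}. It says that $\mathcal C$ has a filtration, indexed by the five Newton strata $b$, with graded pieces $i_1^*T_\mu i_{b!}V_b[-4]$. Here $T_\mu$ is a Hecke operator on the stack ${\rm Bun}_{\mathbf G'}$ of \cite{FS}. The complex $V_b$ of smooth representations of $\mathbf G'_b(\Q_\ell)$ is the partially compactly supported cohomology of an Igusa variety, and it lies in degrees $[0,4]$. For the ordinary $b$ the graded piece is the parabolic induction of a twist of $V_b$, so it lies in degrees $\le4$. For the other four, $\mathbf G'_b$ has a factor which is a non-split inner form of a general linear group.

Let $\mathfrak d$ be the excursion operator attached to a fixed Frobenius element and to the class function $\prod_{i\ne j}(\alpha_i/\alpha_j-\ell)$ on $\GL_4$. It commutes with $T_\mu$, and it defines an element of the Bernstein centre over $R$ of each group $\mathbf G'_b(\Q_\ell)$, see \cite[IX.5, IX.7]{FS}. Let $b$ be non-ordinary. By \cite[Theorem IX.7.2]{FS} and \cite[Theorem 1.0.3]{HKW}, the parameter of any irreducible $\bar\Q_p$-representation of $\mathbf G'_b(\Q_\ell)$ contains a summand $\sigma\oplus\sigma|\cdot|$. So $\mathfrak d$ vanishes on all such representations. The Bernstein centre over $R$ embeds in the centre over $\bar\Q_p$, so $\mathfrak d$ is zero in it. It follows that $\mathfrak d^5$ kills $V_b$, and therefore kills the corresponding graded piece. Hence $\mathfrak d^{20}$ kills $H^i(\mathcal C)$ for $5\le i\le8$, and the endomorphism $\mathfrak d^{80}$ of $\mathcal C$ factors through $\tau_{\le4}\mathcal C$.

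Take invariants under the first congruence subgroup at $\ell$, which is an exact functor. Then $\mathcal C$ becomes a perfect complex over the group ring of $\mathbf G'(\F_\ell)$, because this group acts freely on the Shimura variety. Its derived invariants, which give the cohomology at hyperspecial level, therefore equal its derived coinvariants. Derived coinvariants preserve complexes in degrees $\le4$. So $\mathfrak d^{80}$ kills $H^i_c$ at hyperspecial level for $i>4$. At that level $\mathfrak d$ acts as $D_\ell$, by \cite[Theorem IX.7.4]{FS}.
\end{proof}

\subsection{The middle degree}
Let $M$ be the quotient of $\tH_4(\Z_p)$ by its $\Lambda$-torsion submodule, and let $\tT(M)$ be the closure of the image of $\tT$ in ${\rm End}_\Lambda(M)$.

\begin{proposition}\label{prop_middle}
The ring $\tT(M)$ is Noetherian, and $\Ch(M/\m M)\subset Z$ for each of its maximal ideals $\m$.
\end{proposition}

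\begin{proof}
Let $P_\bullet$ be a finite free complex over $\Lambda$ which computes $\tH^{BM}_*(\Z_p)$. Choose linear maps $\varphi_1,\dots,\varphi_k:P_4/\partial P_5\to\Lambda$ whose common kernel is the torsion submodule. Since $\tH_4=\tH_4^{BM}$, they embed $M$ in $\Lambda^k$. By flatness \cite[Theorem 5.2]{ScT}, they also embed $D(G_0)\otimes_\Lambda M$ in $D(G_0)^k$.

Let $V$ run over the irreducible algebraic representations of $\mathbf G$ over $\bar\Q_p$ with regular highest weight. We claim that a distribution $\lambda$ which kills all these $V$ is zero. There is a nonzero central element $z_0$ of the enveloping algebra which kills the representations with singular highest weight. Then $z_0\lambda$ kills all algebraic functions, and these are dense in the locally analytic functions by Amice's theorem. The claim follows because $D(G_0)$ is a domain. Hence the maps $\varphi_i(\cdot)\xi\in\Hom_\Lambda(M,V)$, for $\xi\in V$, separate the elements of $D(G_0)\otimes_\Lambda M$.

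Each of these maps comes from a cocycle, so it lies in the image of
$$H^4_c(V)\longrightarrow\Hom_\Lambda(\tH_4^{BM},V)=\Hom_\Lambda(\tH_4,V).$$
This arrow factors through $H^4(V)$. Its image is thus a quotient of the interior cohomology, which is cuspidal because the weight is regular. In particular it is a semisimple $\tT$-module. So the elements of $D(G_0)\otimes_\Lambda M$ are separated by Hecke eigenvectors $\psi\in\Hom_\Lambda(M,V)$ whose eigenvalues come from cuspidal automorphic representations.

By \cite[Theorem 2.3.3]{ACC}, each such $\psi$ has a Galois representation $G_S\to\GL_4(\bar\Q_p)$ whose Hodge--Tate weights are given by the infinitesimal character $\chi_V$ of $V$. As $\tT(M)$ embeds in the product of these eigensystems, it carries a determinant of $G_S$ whose coefficients generate it topologically \cite[Example 2.32]{Che}. So it is Noetherian, and we can write $\tT(M)_\m$ as a quotient of some $W[[x_1,\dots,x_d]]$.

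By \cite{PQ}, the coefficients of the Sen polynomial of a determinant are analytic functions on its rigid generic fibre. For central $z$, the number $\chi_V(z)$ is a fixed symmetric polynomial in the Hodge--Tate weights. There is therefore a series $F_z(x)$, convergent on the open polydisc, whose value at the eigenvalues of each $\psi$ that factors through $M_\m$ is $\chi_V(z)$. These $\psi$ kill the image of $z-F_z(x)$. So $z=F_z(x)$ on $D(G_0)\otimes_\Lambda M_\m$. If scalars had to be extended to define $F_z$, a normalized trace brings its coefficients back to $W[1/p]$. Now apply Proposition \ref{prop_casimir} to $M_\m$.
\end{proof}

We can now prove the first of our two bounds.

\begin{theorem}\label{thm_lower}
There is an absolute constant $e$ with the following property. If $h\in H(U)$ and $\dim\T/\Ann(h)\le5$, then $D_\ell^eh=0$ for every split prime $\ell$ not below $S$.
\end{theorem}

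\begin{proof}
We may assume that $h\in H(U)_\m$ for a maximal ideal $\m$ of $\T$. Let $\widetilde\m$ be the preimage of $\m$ in $\tT$. Choose $x_1,\dots,x_d\in\widetilde\m$ such that the $\iota(x_i)$ generate the ideal $\iota(\widetilde\m)\tT(M)$, which is either maximal or the unit ideal. By Proposition \ref{prop_middle}, $M/pM$ is small with respect to $\iota(x)$.

Call a module \emph{almost small} if its image under $D_\ell^k$ is small for some absolute constant $k$. By Lemma \ref{lem_small}, this property passes to subquotients, to the modules $\Ext^i_\Omega(-,\Omega)$, and to extensions of bounded length.

Consider \eqref{eq_PD} with $R=\Z_p$. The edge map $\tH_4^{BM}\to\Hom_\Lambda(\tH_4,\Lambda)$ has torsion-free target. Its kernel is killed by $D_\ell^{4e_1}$, by Proposition \ref{prop_vanishing}. So the kernel of $\tH_4(\Z_p)\to M$ is killed by $D_\ell^{4e_1}$. By the universal coefficient sequence and Proposition \ref{prop_vanishing} again, every $\tH_b(\F_p)$ is almost small with respect to $\iota(x)$. Now \eqref{eq_PD} with $R=\F_p$ shows that $\tH_3^{BM}(\F_p)$ is almost small with respect to $x$. The exact sequence
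$$\tH_3^{BM}(\F_p)\longrightarrow\tH_2^\partial(\F_p)\longrightarrow\tH_2(\F_p)$$
has its last term killed by $D_\ell^{e_1}$. With Lemma \ref{lem_boundary}, this gives an absolute constant $e$ such that $\Ind(D_\ell^eH(U))$ is small with respect to $x$.

Suppose that $D_\ell^eh\ne0$, and let $H'$ be the module it generates over $\T$ and $\F_p[[L_0]]$. By Lemma \ref{lem_top}(1), $H'$ contains a free $\F_p[[L_0]]$-module of rank one. So $\Ind H'$ contains $\F_p[[G_0/N_0]]$ and has dimension at least $12$.

On the other hand, by hypothesis there are $t_1,\dots,t_5\in\m$ such that every element of $\m$ is nilpotent on $H'/tH'$. The module $\Ind(H'/tH')$ is small and the $x_i$ are nilpotent on it, so its characteristic variety lies in $Z$. It is generated by vectors fixed by $N_0$, so its characteristic variety also lies in $Z_\n$. Its dimension is therefore at most $6$. Lemma \ref{lem_small}(3) gives $\dim\Ind H'\le11$, a contradiction.
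\end{proof}

%------------------------------------------------------------------

\section{Upper bounds for the Hecke algebra}\label{sec_upper}

In this section we prove the second bound.

\begin{theorem}\label{thm_upper}
If $h\in H(U)$ is persistent, then $\dim\T/\Ann(h)\le5$.
\end{theorem}

At an Eisenstein ideal we have no bound on the size of the homology at auxiliary levels. So instead of patching modules, we follow a single relation among diamond operators.

\subsection{The Brian\c{c}on--Skoda theorem}
Let $m$ be a power of $p$. We say that elements $y_1,\dots,y_r$ of an $\F_p$-algebra satisfy $(*_m)$ if
$$(y_1\cdots y_r)^{m-1}\in(y_1^m,\dots,y_r^m).$$

\begin{lemma}\label{lem_BS}
\begin{enumerate}
\item Suppose that $(*_m)$ holds modulo an ideal $J$ with $J^{m'}=0$, where $m'$ is a power of $p$. Then $(*_{mm'})$ holds.
\item Let $\kappa$ be a local field of characteristic $p$, let $\mathcal B$ be a complete Noetherian local $\kappa$-algebra with residue field $\kappa$, and let $r\ge1$. There is an $m$ such that, for every prime $\mathfrak Q$ of height less than $r$, any $r$ elements of $\mathcal B_{\mathfrak Q}$ satisfy $(*_m)$.
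\end{enumerate}
\end{lemma}

\begin{proof}
For (1), raise the relation to the power $m'$. For (2), we may assume by (1) that $\mathcal B$ is reduced. It is finite over its subring of $p$-th powers. By Huneke's uniform Brian\c{c}on--Skoda theorem \cite[Theorem 4.13]{Hun}, there is a $k$ such that the integral closure of $\mathfrak a^{j+k}$ lies in $\mathfrak a^j$ for all ideals $\mathfrak a$ and all $j$. The same $k$ works in every localization. We may assume that $(y)$ is a proper ideal of $\mathcal B_{\mathfrak Q}$. The residue field is infinite, so $(y)$ has a reduction $\mathfrak a$ with at most $r-1$ generators. Then $(y_1\cdots y_r)^{m-1}\in\mathfrak a^{r(m-1)-k}$. For $m\ge k+2$ this exponent exceeds $(r-1)(m-1)$, so this ideal is contained in the ideal generated by the $m$-th powers of the generators of $\mathfrak a$. These powers lie in $(y_1^m,\dots,y_r^m)$.
\end{proof}

\subsection{Taylor--Wiles primes}
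Suppose from now on that Theorem \ref{thm_upper} fails. Choose a prime $\PP\supset\Ann(h)$ such that $A=\T/\PP$ has dimension at least $6$. By Theorem \ref{thm_galois}, $A$ is a complete Noetherian local domain, topologically generated by the coefficients of a determinant of $G_S$. Call a two-dimensional representation \emph{large} if the Zariski closure of its image contains $\SL_2$.

\begin{lemma}\label{lem_point}
There is a prime $\eta\subset A$ with $\dim A/\eta=1$ at which the determinant comes from a large continuous representation $\rho:G_S\to\GL_2(\kappa)$. Here $\kappa$ is a finite separable extension of the local field ${\rm Frac}(A/\eta)$.
\end{lemma}

\begin{proof}
A semisimple representation which is not large is a sum of two characters, or is induced from a character of a quadratic extension, or has finite projective image. If this held at the generic point of $A$, class field theory would give $\dim A\le4$, since the abelianization of $G_S$ has $\Z_p$-rank $2$ and that of a subgroup of index two has $\Z_p$-rank at most $4$. So the generic representation is large. Hence there are $g,g'$ in the kernel of the residual determinant such that $f=\tr[g^2,g'^2]-2$ is a nonzero element of the maximal ideal of $A$.

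Choose $\eta$ of dimension one with $f\notin\eta$. Modulo $\eta$, the element $f$ is transcendental over $\F_p$. So the image of $[g^2,g'^2]$ has infinite order in ${\rm PGL}_2$, which excludes all three possibilities above. The representation at $\eta$ is thus large, hence absolutely irreducible, and it is defined over a finite separable extension.
\end{proof}

Let $\ad=M_2(\kappa)$ be the adjoint representation of $\rho$, and write $h^i$ for $\dim_\kappa H^i$.

\begin{lemma}\label{lem_TW}
There is a $k\ge2$ such that for every $n$ there is an auxiliary datum $(Q,n)$ with $|Q|=k$ and the following properties.
\begin{enumerate}
\item For each $\q\in Q$, the integer $p$ is a $p^n$-th power modulo $\q$, and $\rho(\Frob_\q)$ has distinct eigenvalues.
\item The kernel of $H^1(G_S,\ad(1))\to\bigoplus_{\q\in Q}H^1(K_\q,\ad(1))$ has dimension at most $1+h^0(G_S,\ad(1))$.
\end{enumerate}
\end{lemma}

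\begin{proof}
Let $K_\infty=K(\mu_{p^\infty},p^{1/p^\infty})$, and let $G_\infty\subset G_S$ be the subgroup fixing it. Since $K_\infty/K$ is solvable, $\rho|_{G_\infty}$ is large. The classes in $H^1(G_S,\ad(1))$ which vanish on $G_\infty$ therefore form the space $H^1(\Gal(K_\infty/K),\kappa(1))$.

We claim that this space has dimension at most $1+h^0(G_S,\ad(1))$. For odd $p$ this follows from inflation and restriction, as the cyclotomic and Kummer layers are both procyclic. For $p=2$ we must show that $\Gal(K_\infty/K)$ has at most two independent quadratic characters. If $K$ is not $\Q(\sqrt{-1})$ or $\Q(\sqrt{-2})$, this group equals the corresponding group over $\Q$. Each of the fields $\Q$, $\Q(\sqrt{-1})$, $\Q(\sqrt{-2})$ has only two independent quadratic characters unramified outside $2\infty$. This proves the claim.

Now let $\varphi$ be a cocycle whose class is nonzero on $G_\infty$. Then $\rho'(\sigma)=(1+\varepsilon\varphi(\sigma))\rho(\sigma)$ is a nontrivial deformation of $\rho|_{G_\infty}$ to $\kappa[\varepsilon]/\varepsilon^2$. The $\kappa$-algebra spanned by its image is not a conjugate of $M_2(\kappa)$, so it is all of $M_2(\kappa[\varepsilon]/\varepsilon^2)$. Thus $\tr(\varphi(\sigma)\rho(\sigma))$ is not identically zero on $G_\infty$. Each component of the Zariski closure of $\rho'(G_\infty)$ maps onto a union of cosets of $\SL_2$, so the locus where $\rho$ has distinct eigenvalues is open and dense in that closure. Hence there is $\sigma\in G_\infty$ such that $\rho(\sigma)$ has distinct eigenvalues and $\tr(\varphi(\sigma)\rho(\sigma))\ne0$.

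For $\sigma$ fixing $\mu_p$, the number $\tr(\varphi(\sigma)\rho(\sigma))$ depends only on the class of $\varphi$ on the subgroup generated by $\sigma$. Choose $\sigma_1,\dots,\sigma_k$ as above such that the common kernel of these linear forms consists of the classes which vanish on $G_\infty$. By Chebotarev's theorem there are distinct split primes $\q_i\notin S$ which split completely in $K(\mu_{p^n},p^{1/p^n})$ and have $\Frob_{\q_i}$ as close as we like to $\sigma_i$. Having distinct eigenvalues is an open condition, and so is a lower bound for the rank of the linear forms. So these primes satisfy (1) and (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm_upper}}
Put $r=2k$ and $s=|S|$, and take $(Q,n)$ as in Lemma \ref{lem_TW}. For each $\q\in Q$ choose a generator $u$ of $(\OO/\q)^\times$. Let $y_1,\dots,y_r\in\F_p[\Delta]$ be the elements
$$\langle u,1\rangle_\q+\langle1,u\rangle_\q-2,\qquad\langle u,u\rangle_\q-1\qquad(\q\in Q).$$
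As $h$ is persistent, it has a lift $h_Q\in H(U_Q)$. This lift gives a homomorphism $\T_Q\to\T/\Ann(h)\to A$. Let $\PP_Q$ be its kernel. We will show that the $y_i$ satisfy $(*_m)$ in $(\T_Q)_{\PP_Q}$ for some $m$ independent of $n$, and then that this is impossible.

\medskip
\emph{Step 1: a ring independent of $n$.} We use continuous deformations of $\rho$ to complete local $\kappa$-algebras. Let $R$ be a complete Noetherian local $\F_p$-algebra with finite residue field, and let $R\to\kappa$ be a continuous homomorphism whose kernel $\eta$ has dimension one. Write $R^\wedge$ for the completion of $\kappa\otimes R$ at the kernel of the map to $\kappa$. By \cite[\S3.5]{BIP}, $R^\wedge$ is obtained from $\widehat R_\eta[[T]]$ by a finite extension of the coefficient field. In particular it is flat over $R$, and $\dim R^\wedge\le\dim R$, with equality if $R$ is a domain.

The framed deformation ring of a two-dimensional representation of $G_{K_v}$ over a finite field has dimension $4+4[K_v:\Q_p]$ modulo $p$ if $v\mid p$ \cite[Theorem 1.1]{BIP}, and dimension $4$ modulo $p$ if $v\nmid p$ \cite{DHKM}. The framed deformation ring of $\rho|_{G_{K_v}}$ is the completion of such a ring, tensored with $\kappa$, at the point given by a stable lattice. So the completed tensor product $\mathcal R^{\rm loc}$ of these rings over $v\in S$ has dimension at most $4s+8$.

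Let $\rho_v$ be the universal lift at $v$, and put
$$\lambda=\prod_{v\in S}\det\rho_v({\rm Art}_v(p))-1\in\mathcal R^{\rm loc}.$$
By reciprocity, $\lambda$ lies in the maximal ideal. Twist $\rho_v$, for one $v\mid p$, by the unramified character $\Frob_v\mapsto1+T$. This gives an automorphism of $\mathcal R^{\rm loc}[[T]]$ which is trivial modulo $T$, and so fixes every minimal prime. It multiplies $1+\lambda$ by a nonzero power of $1+T$. Hence $\lambda$ lies in no minimal prime, and the ring
$$\mathcal B=(\mathcal R^{\rm loc}/\lambda)[[x_1,\dots,x_{r-3}]]$$
has dimension at most $4s+4+r$. It does not depend on $n$.

\medskip
\emph{Step 2: a presentation.} Let $\mathcal R_Q$ be the universal deformation ring of $\rho$ as a representation of $G_{S\cup Q}$. Adding framings at $S$ gives a power series ring $\mathcal R_Q[[z]]$ in $4s-1$ variables. As in \cite[Lemma 3.2.2]{Kis}, the number of its generators over $\mathcal R^{\rm loc}$ is
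$$g=\dim\ker\Big(H^1(G_{S\cup Q},\ad)\to\bigoplus_{v\in S}H^1(K_v,\ad)\Big)+\sum_{v\in S}h^0(K_v,\ad)-h^0(G_S,\ad).$$
We apply the Greenberg--Wiles formula, which holds over $\kappa$ by passage to the limit from finite quotients of a lattice. The dual Selmer group is the kernel in Lemma \ref{lem_TW}(2). The complex place contributes $-4$, and each $\q\in Q$ contributes $h^0(K_\q,\ad(1))=2$. This gives
$$g\le\big(1+h^0(G_S,\ad(1))\big)-h^0(G_S,\ad(1))-4+r=r-3.$$

Consider the closed subring of $\T_Q/J$ generated by the coefficients of the determinant, and let $R$ be its local factor which maps to $A$. The map $R\to A$ is surjective by Chebotarev's theorem. Let $\PP'$ be its kernel, and form $R^\wedge$ using $R\to A\to\kappa$. By \cite[Theorem 2.22]{Che}, the determinant over $R^\wedge$ comes from a deformation of $\rho$. Its coefficients generate $R^\wedge$, so $\mathcal R_Q\to R^\wedge$ is surjective. By Theorem \ref{thm_galois} and Lemma \ref{lem_TW}(1), the determinant character of this deformation is trivial on ${\rm Art}_\q(p)$ for $\q\in Q$. By reciprocity, $\lambda$ maps to zero. We obtain a surjection
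$$\mathcal B\longrightarrow R^\wedge[[z]].$$

\medskip
\emph{Step 3: the relation.} The ring $R^\wedge[[z]]/\PP'=A^\wedge[[z]]$ has dimension at least $4s+5$. Let $\mathfrak Q$ be a minimal prime of it of maximal dimension. Its preimage in $\mathcal B$ has height at most $r-1$. By flatness $\mathfrak Q$ lies over $\PP'$, and $R^\wedge[[z]]_{\mathfrak Q}$ is faithfully flat over $R_{\PP'}$. By Theorem \ref{thm_galois}, the images of the $y_i$ are of the form $\tr(\tau)-2$ and $\det(\tau)-1$, so they define elements of $R$. Lemma \ref{lem_BS}(2) shows that they satisfy $(*_m)$ in $R^\wedge[[z]]_{\mathfrak Q}$, with $m$ depending only on $\mathcal B$ and $r$. So they satisfy it in $R_{\PP'}$, and hence in $(\T_Q/J)_{\PP_Q}$. By Lemma \ref{lem_BS}(1), they satisfy $(*_m)$ in $(\T_Q)_{\PP_Q}$ for a larger $m$, still independent of $n$.

\medskip
\emph{Step 4: the contradiction.} The element $\nu=\sum_{\delta\in\Delta}\delta$ is nonzero in $(\T_Q)_{\PP_Q}$. Indeed, if $t\nu=0$ with $t\in\T_Q$, then $th_Q$ maps to zero in $H(U_{Q,0})$ by Lemma \ref{lem_top}(2). So the image of $t$ kills $h$, and $t\in\PP_Q$. As $\nu$ spans the socle of $\F_p[\Delta]$, the map $\F_p[\Delta]\to(\T_Q)_{\PP_Q}$ is injective. It splits as a map of $\F_p[\Delta]$-modules, because $\F_p[\Delta]$ is self-injective. So $(*_m)$ holds in $\F_p[\Delta]=\F_p[(\Z/p^n)^r]$.

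This is true for all $n$, so $(*_m)$ holds in $\F_p[[\Z_p^r]]$. But there the $y_i$ form a system of parameters of a regular local ring, hence a regular sequence, and a regular sequence never satisfies $(*_m)$. \qed

%------------------------------------------------------------------

\section{Vanishing in the congruence tower}\label{sec_end}

We now compare the two bounds.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\mathcal N$ be the set of integers $Np^nq_1\cdots q_k$, where $n\geq2$ and the $q_i\equiv1\bmod p$ are distinct primes not dividing $N$. It is directed by divisibility. The group $H^2(\Gamma(N),A)$ is finite. So, by induction on $|A|$, it suffices to prove that $\varinjlim_{N'\in\mathcal N}H^2(\Gamma(N'),\F_p)=0$. The manifold $\Gamma(N')\backslash\mathbb H^3$ is a component of the manifold $Y$ of principal level $N'$. By duality, it suffices to prove that the inverse limit of the groups $H_2(Y,\F_p)$ over these levels is zero.

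Suppose that this limit has a nonzero element. For some tame level $U$, it gives a nonzero class $h\in H(U)$. Fix $n$, choose a prime $q\equiv1\bmod p^n$ which is not below $S$ and splits as $\q\bar\q$, and put $Q=\{\q,\bar\q\}$. The same element gives a lift $h_Q\in H(U_Q)$ of $h$ which is itself persistent, for the tame level $U_Q$ and the set $S\cup Q$. Theorems \ref{thm_upper} and \ref{thm_lower}, applied at this level, show that $D_\ell^eh_Q=0$ for every split $\ell$ not below $S\cup Q$.

For $\sigma\in G_{S\cup Q}$ write $\bar\sigma$ for its conjugate under a fixed complex conjugation. By \eqref{eq_disc}, we have
$${\rm disc}\big(P_\sigma P_{\bar\sigma}^\vee\big)^e=0\quad\text{in }\ \T_Q/(J+\Ann(h_Q))$$
whenever $\sigma$ is a Frobenius element at a split prime of norm $\equiv1\bmod p$. By Chebotarev's theorem and continuity, the same holds for every $\sigma$ fixing $\mu_p$. Take for $\sigma$ a generator of tame inertia at $\q$. By Theorem \ref{thm_galois}, $P_\sigma P^\vee_{\bar\sigma}=\prod_{i=1}^4(X-\delta_i)$, where $\delta_1,\dots,\delta_4$ is a basis of $\Delta\simeq(\Z/p^n)^4$. Since $J^{e_0}=0$, we conclude that
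$$\prod_{i<j}(\delta_i-\delta_j)^{2ee_0}\cdot h_Q=0.$$
The exponent does not depend on $n$, so for large $n$ this product is a nonzero element of $\F_p[\Delta]$. The ideal it generates then contains $\nu=\sum_{\delta\in\Delta}\delta$. So $\nu h_Q=0$, and Lemma \ref{lem_top}(2) gives $h=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_lift}]
The obstruction in (1) lies in $H^2(\Gamma(N),\Z/p^{n-1})$, and it dies by Theorem \ref{thm_main}. For (2), the cokernel of multiplication by an integer $m$ embeds in $\varinjlim_N H^2(\Gamma(N),E_{k,l}(\OO)/m)$. This limit is zero, because $\Gamma(m)$ acts trivially on the coefficients.
\end{proof}

\subsection{The congruence kernel}

\begin{proof}[Proof of Theorem \ref{thm_kernel}]
The group $C$ is the intersection of the profinite completions $\widehat{\Gamma(N)}$, so $H^2(C,\F_p)=\varinjlim_N H^2(\widehat{\Gamma(N)},\F_p)$. The second cohomology of a profinite completion injects into that of the group. Hence $H^2(C,\F_p)=0$ by Theorem \ref{thm_main}. The second cohomology of the maximal pro-$p$ quotient $C(p)$ injects into that of $C$, so $C(p)$ is a free pro-$p$ group.

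Its rank is the dimension of $H^1(C,\F_p)$, which is at most countable. For $n\ge2$ the dimension of $H^1(\Gamma(p^n),\F_p)$ is at least the number of cusps, so it is unbounded. The classes which vanish on $C$ come from the congruence completion of $\Gamma(p^n)$. That completion is the product of a uniform group of dimension $6$ and a fixed finitely generated profinite group, so these classes form a space of bounded dimension. Hence the rank is infinite. Finally, $C^{\rm ab}$ is the product of the groups $C(p)^{\rm ab}\simeq\Z_p^{\mathbb N}$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The proof does not show that $C$ itself is a free profinite group. That would require $H^2(C',\F_p)=0$ for all open subgroups $C'$ of $C$. These correspond to non-congruence subgroups, where no Galois representations are available.
\item The auxiliary primes $q_i$ enter only through Theorem \ref{thm_upper} and the last step of the proof. Removing them for all $N$ is exactly the conjecture of Calegari and Emerton quoted in the introduction.
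\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem{BIP} G. B\"ockle, A. Iyengar, V. Pa\v{s}k\={u}nas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).

\bibitem{CE09} F. Calegari, M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem{CE11} F. Calegari, M. Emerton, \emph{Mod-$p$ cohomology growth in $p$-adic analytic towers of $3$-manifolds}, Groups Geom. Dyn. 5 (2011).

\bibitem{CE12} F. Calegari, M. Emerton, \emph{Completed cohomology: a survey}, London Math. Soc. Lecture Note Ser. 393 (2012).

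\bibitem{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414 (2014).

\bibitem{Chev} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).

\bibitem{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

\bibitem{DPS} G. Dospinescu, V. Pa\v{s}k\={u}nas, B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

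\bibitem{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{GJZ} F. Grunewald, A. Jaikin-Zapirain, P. Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. 144 (2008).

\bibitem{HL} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem{Hev} B. Hevesi, \emph{Local-global compatibility at $p\neq\ell$ for torsion automorphic forms}, arXiv:2606.31698.

\bibitem{Hun} C. Huneke, \emph{Uniform bounds in Noetherian rings}, Invent. Math. 107 (1992).

\bibitem{IM} J. Ivan\v{c}i\'c, V. McDonald, \emph{Infinitesimal characters for the completed cohomology of $\GL_n$ over CM fields}, arXiv:2605.03519.

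\bibitem{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem{Lub} A. Lubotzky, \emph{Free quotients and the congruence kernel of $\SL_2$}, J. Algebra 77 (1982).

\bibitem{Mel} O. V. Mel'nikov, \emph{The congruence kernel of the group $\SL_2(\Z)$}, Dokl. Akad. Nauk SSSR 228 (1976).

\bibitem{NT} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).

\bibitem{PQ} V. Pa\v{s}k\={u}nas, J. Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.

\bibitem{ScT} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

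\bibitem{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{ST} M. H. \c{S}eng\"un, S. T\"urkelli, \emph{On the dimension of cohomology of Bianchi groups}, arXiv:1204.0470.

\bibitem{Serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem{SW} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\end{thebibliography}

\end{document}
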